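\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbf M}
\newcommand{\B}{\mathbf B}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\title[Integral and real minimal fillings]{The gap between integral and real minimal fillings is exponential in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An integral cycle in $\R^N$ can be filled with integer or with real coefficients, and the two least masses may differ. We show that the largest possible ratio between them is $e^{\Theta(N)}$. For the lower bound we construct cycles of middle dimension and calibrate them by a form that depends on the competing filling. For the upper bound we control, at all scales simultaneously, the branching of cycles with coefficients in $\R/\Z$.
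\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic setting and motivation}
Let $T$ be a compactly supported integral $k$-dimensional boundary in $\R^N$. We denote by $\Fill_\Z(T)$ the least mass of an integral current with boundary $T$, and by $\Fill_\R(T)$ the least mass of a normal current with boundary $T$. The first problem is the oriented Plateau problem. The second is its convex relaxation, and its value is the best lower bound that a calibration can give.

\begin{definition}[Integrality gap]
The \textbf{integrality gap} of $\R^N$ is
\[
\Gamma_N \mathrel{\mathop:}= \sup_{T\neq 0}\frac{\Fill_\Z(T)}{\Fill_\R(T)} \ ,
\]
where $T$ ranges over the integral boundaries of all dimensions in $\R^N$.
\end{definition}

\noindent Federer \cite{fed74} showed that $\Fill_\R(T)=\lim_{\nu\to\infty}\Fill_\Z(\nu T)/\nu$, and that the two problems agree for fillings of dimension or codimension one. In particular $\Gamma_3=1$. L.~C.~Young \cite{lcy} found a curve in $\R^4$ with $\Fill_\Z(2T)<2\Fill_\Z(T)$, and Morgan \cite{morgan} and White \cite{white84} gave examples for other multiples.

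\medskip

\noindent In the opposite direction, R.~Young \cite{young} used uniform rectifiability to prove that $\Fill_\Z(T)\le c(\nu,k,N)\Fill_\Z(\nu T)$. He left open how this constant behaves for large $\nu$, and whether the ratio of the integral to the real filling volume is bounded, see \cite[\S1.1]{young}. We know of no published upper bound for $\Gamma_N$ when $N\ge4$, and of no published lower bound that tends to infinity. Here we determine the order of $\log\Gamma_N$.

\subsection{Coefficient groups and branching}
Petrache and Z\"ust \cite{pz} study one-dimensional fillings with coefficients in a normed group. They decide whether minimal fillings branch by looking only at \textbf{stars}, that is, at finite families of coefficients with zero sum. In a normed space the obstruction comes from the extreme points of the unit ball, since two independent ones cannot exchange any part of their coefficient without loss. This is how they single out $\ell_1^n$.

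\medskip

\noindent Stars appear twice in our proofs, although none of the theorems of \cite{pz} is needed. First, we take a star of widely separated extreme points of the mass ball of $\Lambda_d\R^{2d}$ and realize it by periodic families of planes. A diffuse real filling cancels these planes cheaply, while an integral filling has to branch along a very large set. Second, we attach to each star in the normed group $\R/\Z$ a number that measures its branching. This number bounds the error made in lifting the star to $\R$, and it is superadditive when two stars are joined along an edge.

\subsection{Main results}

\begin{theorem}
\label{lower_thm}
For all sufficiently large $N$ there is a polyhedral integral boundary $T\ne0$ of dimension $\lfloor N/2\rfloor$ in $\R^N$ such that
\[
\Fill_\Z(\nu T)\ge e^{N/1000}\Fill_\R(\nu T)\qquad\text{for all integers } 1\le\nu\le N^N \ .
\]
\end{theorem}

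\noindent Exponential growth is also the worst that can occur.

\begin{theorem}
\label{upper_thm}
There is an absolute constant $C$ such that $\Fill_\Z(T)\le C^N\Fill_\R(T)$ for every integral boundary $T$ in $\R^N$. Hence $\Gamma_N=e^{\Theta(N)}$.
\end{theorem}

\noindent Theorem~\ref{upper_thm} follows from two statements about \textbf{cellular chains}, i.e.\ finite combinations of faces of the unit grid of $\R^N$.

\begin{proposition}
\label{half_prop}
If $S$ is a real cellular chain with integral boundary, then some cellular chain $S'$ with coefficients in $\frac12\Z$ satisfies $\partial S'=\partial S$ and $\M(S')\le CN^2\M(S)$.
\end{proposition}

\begin{proposition}
\label{two_prop}
If $S$ is a cellular chain with coefficients in $\frac12\Z$ and with integral boundary, then some integral cellular chain $S'$ satisfies $\partial S'=\partial S$ and $\M(S')\le C^N\M(S)$.
\end{proposition}

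\noindent Without the bound on the constant, Proposition~\ref{two_prop} is the case $\nu=2$ of \cite[Theorem~1.2]{young}; our proof is independent of that result. Cellular mass corresponds to the $\ell_1$-norm on multivectors, and for this norm Proposition~\ref{half_prop} gives a polynomial gap for even multiples. So the growth in Theorem~\ref{lower_thm} is an effect of the Euclidean norm, in line with the special role of $\ell_1$ in \cite{pz}. We do not determine the base of the exponential, nor the growth in $N$ for fixed $k$.

\medskip

\noindent Several tools are borrowed. Periodic families of planes are used by Burago and Ivanov \cite{bi}, and calibrations that vanish away from a given surface by Lawlor \cite{lawlor}. The Gaussian identities in Lemma~\ref{field_lem} are standard in estimation theory, see \cite{verdu}. Comparing a cycle with its approximations at all dyadic scales gives the bound with a logarithmic loss in \cite{young}. The random cut of the circle comes from D\'avila and Ignat \cite{di}, and summing a defect of slices over scales is in the spirit of \cite{ckn}.

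\medskip

\noindent Throughout, $C$ denotes an absolute constant that may change from line to line.

\section{Proof of Theorem~\ref{lower_thm}}
\noindent Orthogonal projections do not increase mass. It is therefore enough to treat $N=2d$ and to obtain the ratio $e^{d/400}/(2\sqrt N)$. In this section $d$ is large, $o(1)$ refers to $d\to\infty$, and matrices and tensors carry the Hilbert--Schmidt norm $\|\cdot\|$.

\subsection{The cycle}
For a permutation $\alpha$ of $\{1,\dots,d\}$ let
\[
\zeta_\alpha \mathrel{\mathop:}= (e_1+e_{d+\alpha(1)})\wedge\dots\wedge(e_d+e_{d+\alpha(d)}) \ .
\]
We write $P_\alpha$ both for the plane of $\zeta_\alpha$ and for the orthogonal projection onto it. Then $P_\alpha=\frac12(\id+J_\alpha)$, where $J_\alpha$ exchanges $e_i$ and $e_{d+\alpha(i)}$. Note that $\tr J_\alpha=0$ and $\|J_\alpha\|^2=2d$.

\begin{lemma}
\label{code_lem}
There are a nonempty set $\mathcal C$ of at most $5^d$ permutations and signs $\epsilon_\alpha$ such that $\sum_{\alpha\in\mathcal C}\epsilon_\alpha\zeta_\alpha=0$ and $0\le\langle J_\alpha,J_\beta\rangle\le o(d)$ for distinct $\alpha,\beta\in\mathcal C$.
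\end{lemma}
\begin{proof}
The number $\frac12\langle J_\alpha,J_\beta\rangle$ counts the places where $\alpha$ and $\beta$ agree. Let $s=\lceil3d/\log d\rceil$. At most $d!/s!$ permutations agree with a given one in $s$ or more places, and $s!\ge5^d$. So we can greedily choose $5^d$ permutations that pairwise agree in fewer than $s$ places.

Each $\zeta_\alpha$ has at most $4^d$ coordinates, all in $\{0,\pm1\}$. Since $2^{5^d}>(2\cdot5^d+1)^{4^d}$, two different subsets of our family have the same sum. We take their difference.
\end{proof}

\noindent Let $T_\alpha$ be the sum of the distinct planes $z+P_\alpha$, $z\in\Z^N$, each oriented by $\epsilon_\alpha\zeta_\alpha$ and taken with multiplicity two. The periodic cycle $T_\infty \mathrel{\mathop:}= \sum_{\alpha\in\mathcal C}T_\alpha$ has mass $m \mathrel{\mathop:}= 2|\mathcal C|2^{d/2}$ per unit cube.

\begin{lemma}
\label{cycle_lem}
For every large integer $R$ there is a polyhedral integral boundary $T$ with $\Fill_\R(T)\le2\sqrt N mR^N$ that agrees with $T_\infty$ in $(R_0,R-R_0)^N$. Here $R_0$ does not depend on $R$.
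\end{lemma}
\begin{proof}
The cycle $\frac12T_\infty$ is the lift of a cycle in $\R^N/\Z^N$ with homology class $\sum\epsilon_\alpha\zeta_\alpha=0$. Hence there is an integral polyhedral $(d+1)$-chain $W_0$ in $\R^N$ such that the integer translates of $\partial W_0$ sum to $\frac12T_\infty$. Put
\[
W \mathrel{\mathop:}= W_0+(-1)^d(-\id)_\#W_0 \ .
\]
The integer translates of $\partial W$ sum to $T_\infty$, and $W$ vanishes on constant forms. Let $W_R$ be the sum of the translates of $W$ by $\{1,\dots,R\}^N$ and let $T \mathrel{\mathop:}= \partial W_R$. Then $\M(T)=mR^N+O(R^{N-1})$ as $R\to\infty$.

Let $\overline W$ be the average of the translates of $W_R$ by $y\in[0,1]^N$. Because $W$ vanishes on constant forms, $\overline W$ is supported within bounded distance of $\partial[0,R]^N$, and $\M(\overline W)=O(R^{N-1})$. By averaging the straight homotopies we see that $T-\partial\overline W$ bounds a normal current of mass at most $\sqrt N\,\M(T)$.
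\end{proof}

\subsection{A contracting vector field}
We fix
\[
L \mathrel{\mathop:}= e^{0.052d} \ ,\qquad r \mathrel{\mathop:}= e^{-0.014d} \ ,\qquad H \mathrel{\mathop:}= 0.118d^2+d^{3/2} \ .
\]
Integrality will enter the proof only through the hypothesis of the next lemma.

\begin{lemma}
\label{field_lem}
Let $\mu$ be a compactly supported probability measure on $\R^N$ and let $E$ be a compact set with $\mu(\B(x,2r))\ge e^{-H}$ for all $x\in E$. Then there are a smooth vector field $v$ with symmetric derivative $X=Dv$, and a Borel set $E_0\subset E$ with $\mu(E_0)\le2\exp(-d^{3/2}/300)$, such that:
\begin{enumerate}
\item On $E$ we have $|v|\le L/N$, $\|X\|\le Cd$ and $\|DX\|\le Cd/r$.
\item On $E\setminus E_0$ the function $a \mathrel{\mathop:}= -\frac1d\tr X$ satisfies
\[
\tfrac7{33}-o(1)\le a\le2+o(1) \ ,\qquad\|X\|^2\le(a+o(1))d \ .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g$ be a standard Gaussian vector in $\R^N$. Let $p_t$ be the density of the convolution of $\mu$ with the law of $\sqrt t g$, and let $u_t=\log p_t$. Put $t_0=r^2$, $t_1=L^2/N^4$ and $\Lambda=\log(t_1/t_0)=(0.132-o(1))d$. With all time integrals taken over $[t_0,t_1]$, define
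\begin{gather*}
v(x)=\frac1\Lambda\int\E\,\nabla u_t(x+\sqrt tg)\,dt \ ,\\
\mathcal I(x)=\int\E|\nabla u_t(x+\sqrt tg)|^2\,dt \ ,\qquad
\mathcal A(x)=-\int\E\,\Delta u_t(x+\sqrt tg)\,dt \ .
\end{gather*}
Then $v$ is a gradient and $a=\mathcal A/(\Lambda d)$. Since $\mu$ has compact support, $\nabla u_t$ grows at most linearly and $D^2u_t$ is bounded. This justifies the differentiations and integrations by parts below.

\medskip

\noindent (1): If $F(x)=\E f(x+\sqrt tg)$, then
\[
\partial_iF=t^{-1/2}\,\E[g_if] \ ,\qquad \partial_i\partial_jF=t^{-1}\,\E[(g_ig_j-\delta_{ij})f] \ .
\]
Bessel's inequality gives $\|DF\|^2\le\E|f|^2/t$ and $\|D^2F\|^2\le2\E|f|^2/t^2$. By the Cauchy--Schwarz inequality in $t$,
\begin{equation}
\label{bessel_eq}
|v|^2\le t_1\mathcal I/\Lambda^2 \ ,\qquad\|X\|^2\le\mathcal I/\Lambda \ ,\qquad\|DX\|^2\le2\mathcal I/(t_0\Lambda^2) \ .
\end{equation}
Write $u_t=-f_t-d\log(2\pi t)$, where
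\[
f_t(z)=-\log\int e^{-|z-y|^2/2t}\,d\mu(y)\ge0 \ .
\]
The probability measure $\mu_z=e^{f_t(z)-|z-y|^2/2t}\mu$ has nonnegative entropy relative to $\mu$, which means that $\int|z-y|^2d\mu_z\le2tf_t(z)$. As $t\nabla u_t(z)=\int(y-z)\,d\mu_z$, we get $t|\nabla u_t|^2\le2f_t$.

For $x\in E$ and $t\ge t_0$ the hypothesis gives
\[
\E f_t(x+\sqrt tg)\le H' \mathrel{\mathop:}= H+N+4 \ .
\]
Hence $\mathcal I\le2H'\Lambda$ on $E$, and (1) follows from \eqref{bessel_eq}.

\medskip

\noindent (2): From $2\partial_tu_t=\Delta u_t+|\nabla u_t|^2$ we obtain
\[
\tfrac{d}{dt}\E\,u_t(x+\sqrt tg)=\E\bigl(\Delta u_t+\tfrac12|\nabla u_t|^2\bigr)(x+\sqrt tg) \ .
\]
We integrate this in $t$ and use $\E f_{t_0}\le H'$ and $f_{t_1}\ge0$. On $E$ this yields
\begin{equation}
\label{entropy_eq}
\mathcal A-\tfrac12\mathcal I\ge K \mathrel{\mathop:}= d\Lambda-H'=(0.014-o(1))d^2 \ .
\end{equation}

Next we show that $\mathcal A$ and $\mathcal I$ nearly agree at most points. Let $\delta=d^{-1/4}$ and
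\[
E_\pm=\{x\in E \ | \ \pm(\mathcal A-\mathcal I)>\delta\mathcal A\} \ ,\qquad E_0=E_+\cup E_- \ .
\]
Fix a sign with $\mu(E_\pm)>0$. Let $\mu'$ be $\mu$ conditioned on $E_\pm$, and define $q_t$ from $\mu'$ as $p_t$ was defined from $\mu$. The relative entropy $\int q_t\log(q_t/p_t)$ lies between $0$ and $h \mathrel{\mathop:}= -\log\mu(E_\pm)$, and its derivative in $t$ is $-\frac12\int|\nabla\log(q_t/p_t)|^2q_t$. Therefore
\begin{align*}
\delta\int\mathcal A\,d\mu' &\le\Bigl|\int(\mathcal I-\mathcal A)\,d\mu'\Bigr|
=\Bigl|\iint\nabla u_t\cdot\nabla\log(p_t/q_t)\,q_t\,dz\,dt\Bigr|\\
&\le\Bigl(2h\int\mathcal I\,d\mu'\Bigr)^{1/2} \ .
\end{align*}
By \eqref{entropy_eq} we have $\mathcal I\le2\mathcal A$ and $\mathcal A\ge K$ on $E$. So $h\ge\delta^2K/4\ge d^{3/2}/300$.

On $E\setminus E_0$, \eqref{entropy_eq} gives $\mathcal A\ge2K/(1+\delta)$, whence $a\ge\frac{0.028}{0.132}-o(1)=\frac7{33}-o(1)$. Moreover \eqref{bessel_eq} gives $\|X\|^2\le(1+\delta)ad$. Finally $(ad)^2\le2d\|X\|^2$ shows that $a\le2(1+\delta)$.
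\end{proof}

\noindent With $v$ as in the lemma we set
\[
G \mathrel{\mathop:}= \id+\tfrac15v \ ,\qquad b_\alpha \mathrel{\mathop:}= \tfrac1d\langle J_\alpha,X\rangle \ ,
\]
and we let $j_\alpha$ be the $d$-dimensional Jacobian of $P_\alpha G:\R^N\to P_\alpha$. We call $\alpha\in\mathcal C$ \textbf{active} at $x$ if $b_\alpha(x)\ge0.001$.

\begin{lemma}
\label{jacobian_lem}
At each point of $E\setminus E_0$ the following hold:
\begin{enumerate}
\item At most $C$ permutations are active.
\item $j_\alpha\le e^{0.049d}$ for all $\alpha$.
\item $j_\alpha\le e^{-0.0167d}$ if $b_\alpha\le0.002$.
\item For $\beta\neq\alpha$ in $\mathcal C$, the map $P_\alpha DG:P_\beta\to P_\alpha$ has determinant at most $0.99^d$ in absolute value.
\end{enumerate}
\end{lemma}
\begin{proof}
If $q$ permutations are active, then summing over them gives
\[
0.001qd\le\|X\|\,\Bigl\|\sum J_\alpha\Bigr\|\le\sqrt{3d}\,\sqrt{2dq+o(d)q^2} \ ,
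\]
which proves (1). By the arithmetic--geometric mean inequality,
\begin{align*}
\log j_\alpha&\le\tfrac d2\log\bigl(\|P_\alpha DG\|^2/d\bigr)\le\tfrac15\tr(P_\alpha X)+\tfrac1{50}\|X\|^2\\
&\le\tfrac d{10}\bigl(b_\alpha-0.8a+o(1)\bigr) \ .
\end{align*}
Together with $a\ge\frac7{33}-o(1)$ this gives (3).

The matrices $\id$ and $J_\alpha$ are orthogonal to each other, so $\frac d2(a^2+b_\alpha^2)\le\|X\|^2$. Thus $(a-1)^2+b_\alpha^2\le1+o(1)$ and $b_\alpha-0.8a\le\sqrt{1.64}-0.8+o(1)<0.485$, which proves (2).

Finally $\|P_\alpha P_\beta\|^2=\frac d2+o(d)$. Hence the map in (4) has norm at most $(\frac1{\sqrt2}+\frac{\sqrt2}5+o(1))\sqrt d\le0.99\sqrt d$, and (4) follows from the arithmetic--geometric mean inequality.
\end{proof}

\subsection{The calibration}
\begin{proof}[Proof of Theorem~\ref{lower_thm}]
Let $T$ be as in Lemma~\ref{cycle_lem}, with $R$ large in terms of $d$. Let $U$ be a mass minimizing integral current with $\partial U=\nu T$, and assume by contradiction that $\M(U)\le e^{d/400}\nu mR^N$. Put $\gamma(x)=e^{-|x|^2/L^2}$ and $V=\int\gamma=\pi^dL^N$.

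\medskip

\noindent \textbf{Step 1: localization.} There are at least $\frac34R^N$ points $z\in\Z^N$ such that $T=T_\infty$ near $\B(z,4NL)$. For every $x$ we have $\sum_z\gamma(x-z)\le2V$, and $x$ lies in at most $(9NL)^N$ of these balls. By Markov's inequality one such point, which we translate to the origin, satisfies
\begin{equation}
\label{local_eq}
\int\gamma\,d\|U\|\le8e^{d/400}\nu mV \ ,\qquad(\|U\|+\|\nu T\|)(\B(0,4NL))\le N^{CN}L^N \ .
\end{equation}
Here we used $\nu m\le N^{CN}$. Let $\mu$ be the normalized restriction of $\|U\|+\|\nu T\|$ to $\B(0,4NL)$, and let $E=\spt U\cap\B(0,3NL)$.

If $x\in E$ is within distance $r$ of $\spt T$, then $\B(x,2r)$ contains a $d$-disc of $T$ of radius $r$. Otherwise the monotonicity formula \cite[5.4.3, 5.4.5]{fed69} shows that $\|U\|(\B(x,r))$ is at least the volume of a $(d+1)$-disc of radius $r$. In both cases
\[
\mu(\B(x,2r))\ge N^{-CN}r^{d+1}L^{-N}\ge e^{-H} \ .
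\]
So Lemmas~\ref{field_lem} and~\ref{jacobian_lem} apply.

\medskip

\noindent \textbf{Step 2: the form.} Choose a smooth $\eta\ge0$ with $\eta(s)=e^{-s^2}$ on $[0,N]$, $\eta=0$ on $[N+1,\infty)$, $\eta\le e^{-s^2}$ and $|\eta'|\le CNe^{-s^2}$. Fix a smooth $\chi:\R\to[0,1]$ that vanishes on $(-\infty,0.001]$ and equals $1$ on $[0.002,\infty)$. Let $\mathrm{vol}_\alpha$ be the volume form of $P_\alpha$, oriented as in $T_\alpha$. Define
\[
\theta_\alpha \mathrel{\mathop:}= \eta\bigl(|x-P_\alpha x|/L\bigr)\,(P_\alpha G)^*\bigl(\eta(|\cdot|/L)\,\mathrm{vol}_\alpha\bigr) \ ,\qquad
\omega \mathrel{\mathop:}= \sum_{\alpha\in\mathcal C}\chi(b_\alpha)\,\theta_\alpha \ .
\]
Since $|G-\id|\le L/N$ on $E$, these forms vanish near $E\cap\{|x|\ge2NL\}$. We can thus cut them off so that they are supported in $\B(0,3NL)$, without changing them near $E$.

The pullback in $\theta_\alpha$ is closed. Using $|G-\id|\le L/N$ once more, on $E$ we have
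\begin{equation}
\label{form_eq}
|\theta_\alpha|\le Cj_\alpha\gamma \ ,\qquad|d\theta_\alpha|\le CNL^{-1}j_\alpha\gamma \ ,\qquad|\nabla b_\alpha|\le CN/r \ .
\end{equation}
By Lemma~\ref{field_lem}(1), all integrands below are at most $N^{CN}$ on $E$. By \eqref{local_eq} the set $E_0$ therefore contributes at most $N^{CN}L^N\exp(-d^{3/2}/300)=o(V)$ to each integral.

\medskip

\noindent \textbf{Step 3: the two sides of Stokes' formula.} On $E\setminus E_0$, \eqref{form_eq} and Lemma~\ref{jacobian_lem}(1)--(3) give
\[
|d\omega|\le CN\bigl(e^{0.049d}L^{-1}+e^{-0.0167d}r^{-1}\bigr)\gamma\le e^{-0.0026d}\gamma \ .
\]
So \eqref{local_eq} implies that $|U(d\omega)|=o(\nu mV)$.

Now consider a plane of $T_\alpha$ at distance at most $(N+1)L$ from the origin. On this plane the first factor of $\theta_\alpha$ is constant, and $\theta_\alpha$ is supported in the disc $\{|P_\alpha x|\le(N+2)L\}$, which lies in $E$. On this disc $P_\alpha G$ differs from $P_\alpha$ by at most $L/N$, so it has degree one over the support of $\eta(|\cdot|/L)$. Hence $T_\alpha(\theta_\alpha)$ does not change if $G$ is replaced by the identity, and
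\[
\sum_\alpha T_\alpha(\theta_\alpha)\ge\int_{\B(0,NL)}\gamma\,d\|T_\infty\|\ge\tfrac12mV \ .
\]
We have
\[
T(\omega)=\sum_\alpha T_\alpha(\theta_\alpha)-\sum_\alpha T_\alpha\bigl((1-\chi(b_\alpha))\theta_\alpha\bigr)+\sum_\beta T_\beta\Bigl(\sum_{\alpha\ne\beta}\chi(b_\alpha)\theta_\alpha\Bigr) \ .
\]
The second sum is $o(mV)$ by Lemma~\ref{jacobian_lem}(3). The third is $o(mV)$ by parts (1) and (4) of the same lemma. Thus $\nu T(\omega)\ge\frac14\nu mV$, which contradicts $\nu T(\omega)=U(d\omega)$.

We conclude that $\Fill_\Z(\nu T)>e^{d/400}\nu mR^N$, while $\Fill_\R(\nu T)\le2\sqrt N\nu mR^N$.
\end{proof}

\section{Proof of Propositions~\ref{half_prop} and~\ref{two_prop}, and of Theorem~\ref{upper_thm}}

\subsection{Stars in the circle group}
For $g\in\R/\Z$ let $|g|$ be its distance to $0$. We use two further norms on this group,
\[
\psi(g) \mathrel{\mathop:}= \min\{1,8|g|\} \ ,\qquad\varphi(g) \mathrel{\mathop:}= |g|(1-|g|) \ .
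\]
If $g,g'$ have representatives $s,t\in[0,1)$, then $\varphi(g)+\varphi(g')-\varphi(g+g')$ equals $2st$ or $2(1-s)(1-t)$. In particular it is at least $2|g||g'|$.

\medskip

\noindent Let $\theta$ be uniformly distributed in $[\frac14,\frac38]$. If $g$ has the representative $t\in(-\frac12,\frac12]$, put $\lambda(g)=t$ if $|t|<\theta$, and $\lambda(g)=t-\frac12\operatorname{sign}t$ otherwise. Then $\lambda$ is odd, $|\lambda(g)|\le|g|$, and $\lambda(g)\equiv g$ modulo $\frac12\Z$. Moreover
\begin{equation}
\label{additive_eq}
\lambda(g+y)=\lambda(g)+y\qquad\text{for real $y$ with } |y|<\bigl||g|-\theta\bigr| \ .
\end{equation}

\begin{lemma}
\label{star_lem}
The following estimates hold:
\begin{enumerate}
\item If $\sum_ig_i=0$, then $\E\bigl|\sum_i\lambda(g_i)\bigr|\le3\bigl(\sum_i\psi(g_i)-2\bigr)_+$.
\item $\E|\lambda(g)+\lambda(g')-\lambda(g+g')|\le C\bigl(\varphi(g)+\varphi(g')-\varphi(g+g')\bigr)$.
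\end{enumerate}
\end{lemma}
\begin{proof}
(1): Let $|g_1|\ge|g_2|\ge\cdots$, $b=\sum\psi(g_i)-2$ and $t=\sum\lambda(g_i)$. Since $|t|\le(b+2)/2$, we may assume that $b<\frac12$. If $|g_1|<\frac14$, then $t$ is an integer with $|t|\le(b+2)/4<1$, so $t=0$.

If $|g_1|\ge\frac14$, then $|g_2|\ge\frac18$, because otherwise $\sum_{i\ge2}\psi(g_i)\ge8|g_1|\ge2$ and $b\ge1$. Hence $b=8\sum_{i\ge3}|g_i|$. With $y=\sum_{i\ge3}\lambda(g_i)$ we have $t=\lambda(g_1)+y-\lambda(g_1+y)$. By \eqref{additive_eq} this is nonzero with probability at most $16|y|\le2b$, and $|t|\le\frac54$.

\medskip

\noindent (2): Let $|g|\ge|g'|$. The expression is bounded, and it vanishes if $|g|<\frac18$. Otherwise, by \eqref{additive_eq}, it is nonzero with probability at most $16|g'|\le128|g||g'|$.
\end{proof}

\subsection{Random collapses}
Let $S$ be a real cellular $n$-chain with integral boundary, $n\ge1$. Its reduction $A_0$ modulo $1$ is a cycle with coefficients in $\R/\Z$. We coarsen it one coordinate at a time.

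\medskip

\noindent Step $j=0,1,\dots$ acts on the coordinate $i\equiv j+1\pmod N$ by $x_i\mapsto\lfloor(x_i+\epsilon_j)/2\rfloor$, where the $\epsilon_j\in\{0,1\}$ are uniform and independent of each other and of $\theta$. It defines a chain map $c_j$ from one copy of the grid, called grid $j$, to the next.
\begin{itemize}
\item The cells that do not contain the direction $i$ are identified in \textbf{pairs} $\sigma',\sigma''$, with image $\bar\sigma$.
\item The cell between $\sigma'$ and $\sigma''$ is their \textbf{connector}, and it is sent to zero.
\item All other cells \textbf{survive}. They correspond bijectively to the cells of grid $j+1$ that contain the direction $i$.
\end{itemize}
A given cell containing the direction $i$ survives with probability $\frac12$. We set $A_{j+1} \mathrel{\mathop:}= c_jA_j$. Almost surely the support is eventually collapsed to a point, so $A_j=0$ for large $j$.

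\medskip

\noindent Let $s_j$ be the chain map induced by $x_i\mapsto2x_i-\epsilon_j$. Then $\id-s_jc_j=\partial h_j+h_j\partial$, where $h_j$ sends the upper cell of each pair to its connector, suitably oriented, and all other cells to zero.

The \textbf{weight} of a cell of grid $j$ is $w_j(\sigma) \mathrel{\mathop:}= \M(s_0\cdots s_{j-1}\sigma)$. It is a product of side lengths, one for each direction of $\sigma$, which lie in $[\rho_j/2,2\rho_j]$ for $\rho_j \mathrel{\mathop:}= 2^{j/N}$. We note that
\begin{equation}
\label{geometric_eq}
\sum_{j\le l}\rho_j^q\le\frac{2N}q\rho_l^q\qquad\text{for }1\le q\le N \ .
\end{equation}

\begin{lemma}
\label{telescope_lem}
Let $u_j$ be real $n$-chains in grid $j$ that vanish for large $j$. Assume that $\partial u_j$ and $y_j \mathrel{\mathop:}= c_ju_j-u_{j+1}$ have coefficients in a subgroup of $\R$. Then there is a chain $Z$ with coefficients in this subgroup such that $\partial Z=\partial u_0$ and
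\[
\M(Z)\le\sum_j\Bigl(2\rho_j\sum_\sigma w_j(\sigma)|\partial u_j(\sigma)|+\sum_\tau w_{j+1}(\tau)|y_j(\tau)|\Bigr) \ .
\]
\end{lemma}
\begin{proof}
We have $u_j-s_ju_{j+1}=\partial h_ju_j+h_j\partial u_j+s_jy_j$. So we can take $Z=\sum_js_0\cdots s_{j-1}(h_j\partial u_j+s_jy_j)$.
\end{proof}

\noindent Let $\Psi_j \mathrel{\mathop:}= \E\sum_\tau w_j(\tau)\psi(A_j(\tau))$ and $\Delta_j \mathrel{\mathop:}= \Psi_j-\Psi_{j+1}$. A surviving cell doubles its weight, so the cells containing the direction $i$ contribute nothing to $\Delta_j$. Hence
\begin{equation}
\label{drop_eq}
\Delta_j=\E\sum_{\text{pairs}}w_j(\tau')D(\tau',\tau'') \ ,
\end{equation}
where $D(\tau',\tau'') \mathrel{\mathop:}= \psi(A_j(\tau'))+\psi(A_j(\tau''))-\psi(A_{j+1}(\bar\tau))\ge0$. It follows that $\sum_j\Delta_j\le\Psi_0\le8\M(S)$. The same holds with $\varphi$ in place of $\psi$.

\medskip

\noindent Up to signs, the coefficients of $A_j$ around an $(n-1)$-cell $\sigma$ form a star. We define its \textbf{branching} as
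\[
\beta_j(\sigma) \mathrel{\mathop:}= \Bigl(\sum_{\tau\supset\sigma}\psi(A_j(\tau))-2\Bigr)_+ \ .
\]

\begin{lemma}
\label{branch_lem}
Let $B_j \mathrel{\mathop:}= \E\sum_\sigma w_j(\sigma)\beta_j(\sigma)$. Then $\sum_j\rho_jB_j\le CN^2\M(S)$.
\end{lemma}
\begin{proof}
A surviving cell keeps its star. So the cells containing the direction $i$ contribute equally to $B_j$ and $B_{j+1}$.

For a pair $\sigma',\sigma''$ with connector $\kappa$, let $p'$ and $p''$ be the sums of $\psi$ over the two stars, and let $e=2\psi(A_j(\kappa))$. Since both stars have zero sum, $e\le\min\{2,p',p''\}$. Consequently
\[
(p'+p''-e-2)_+\ge(p'-2)_++(p''-2)_+ \ .
\]
The sum of $\psi$ over the star of $\bar\sigma$ is $p'+p''-e-\sum_{\bar\tau\supset\bar\sigma}D(\tau',\tau'')$, and therefore
\[
\beta_j(\sigma')+\beta_j(\sigma'')\le\beta_{j+1}(\bar\sigma)+\sum_{\bar\tau\supset\bar\sigma}D(\tau',\tau'') \ .
\]
Each $\bar\tau$ has $2n$ facets, so \eqref{drop_eq} gives $B_j\le B_{j+1}+4n\Delta_j/\rho_j$. Moreover $B_j\le4n\Psi_0/\rho_j\to0$. Thus $B_j\le4n\sum_{l\ge j}\Delta_l/\rho_l$, and we conclude with \eqref{geometric_eq}.
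\end{proof}

\begin{proof}[Proof of Proposition~\ref{half_prop}]
Let $u_j(\tau) \mathrel{\mathop:}= \lambda(A_j(\tau))$, so that Lemma~\ref{telescope_lem} applies with the subgroup $\frac12\Z$. Since $\lambda$ is odd, Lemma~\ref{star_lem}(1) bounds the average of $|\partial u_j(\sigma)|$ over $\theta$ by $3\beta_j(\sigma)$. The chain $y_j$ is supported on images of pairs, where Lemma~\ref{star_lem}(2) applies. By Lemma~\ref{branch_lem} and by \eqref{drop_eq} for $\varphi$ we get $\E\,\M(Z)\le CN^2\M(S)$. We take $S'=S-u_0+Z$ for a suitable outcome.
\end{proof}

\subsection{Coefficients of order two}
No odd function lifts $\frac12\in\R/\Z$, so in this case we have to choose orientations. Let $S$ be as in Proposition~\ref{two_prop}. We regard $A_j$ as a set of $n$-cells, and write $\lesssim$ for inequalities up to a factor $C^N$.

\medskip

\noindent A \textbf{merge} is a pair $\tau',\tau''\in A_j$. A \textbf{junction} is an $(n-1)$-cell contained in four or more cells of $A_j$. By \eqref{drop_eq} and Lemma~\ref{branch_lem},
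\begin{equation}
\label{count_eq}
\sum_j\rho_j^n\,\E\,\#\{\text{merges and junctions in grid } j\}\lesssim\M(S) \ .
\end{equation}
A cell of dimension less than $n$ is \textbf{regular} if it lies in no junction. The image $\bar\sigma$ of a pair is \textbf{clean} if $\bar\sigma,\sigma',\sigma''$ are regular and $\bar\sigma$ is not contained in the image of a merge.

\medskip

\noindent For a regular cell $\sigma$ of grid $j$ we define a two-dimensional complex $K(\sigma)$. Its vertices are the cells of $A_j$ that contain $\sigma$, and two of them are joined by an edge if they share a facet. For each $(n-2)$-cell containing $\sigma$, the vertices and edges that contain this cell form disjoint circles, and we attach a disc along each circle.

Put $b(\sigma) \mathrel{\mathop:}= \dim H_1(K(\sigma);\Z_2)\le3^N$, and $b(\sigma) \mathrel{\mathop:}= 0$ if $\sigma$ is not regular. Then $b(\sigma)=0$ if $\dim\sigma\ge n-2$.

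A choice of orientations of $n$-cells is \textbf{coherent} along an edge of $K(\sigma)$ if the boundaries cancel on the corresponding facet. Along each attached circle there is a coherent choice, and coherence along all its edges but one implies coherence along the last, because $\partial\partial=0$. So the obstruction to a coherent orientation of all cells of $A_j$ containing $\sigma$ is a class in $H^1(K(\sigma);\Z_2)$, and it vanishes if $b(\sigma)=0$.

\medskip

\noindent We call a vertex $v$ of grid $j\ge1$ \textbf{good} if it is clean and $b(v)=0$, and \textbf{bad} otherwise.

\begin{lemma}
\label{bad_lem}
$\sum_j\rho_j^n\,\E\,\#\{\text{bad vertices in grid } j\}\lesssim\M(S)$.
\end{lemma}
\begin{proof}
Let $\bar\sigma$ be clean, with connector $\kappa$ and $\dim\bar\sigma\le n-3$. Then $K(\sigma')\cap K(\sigma'')=K(\kappa)$. We compare $K(\sigma')\cup K(\sigma'')$ with $K(\bar\sigma)$, using that there are no merges or junctions.
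\begin{itemize}
\item The vertices outside $K(\kappa)$ correspond bijectively to those of $K(\bar\sigma)$.
\item A vertex of $K(\kappa)$ is a connector, with one neighbor across its lower facet and one across its upper facet. It subdivides an edge of $K(\bar\sigma)$.
\item An edge of $K(\kappa)$ divides a disc of $K(\bar\sigma)$ into a disc of $K(\sigma')$ and a disc of $K(\sigma'')$.
\end{itemize}
All other edges and discs of $K(\bar\sigma)$ appear unchanged. So the union is a subdivision of $K(\bar\sigma)$ with the discs of $K(\kappa)$ attached. Attaching discs does not increase $\dim H_1$, and the Mayer--Vietoris sequence gives
\begin{equation}
\label{mv_eq}
b(\sigma')+b(\sigma'')\le b(\bar\sigma)+b(\kappa) \ .
\end{equation}

Let $b^p_j$ be the expected sum of $w_j(\sigma)b(\sigma)$ over the $p$-cells of grid $j$. Surviving cells keep their value of $b$. So for $p\le n-3$, \eqref{mv_eq} implies
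\[
b_j^p\le b_{j+1}^p+2\rho_j^{-1}b_j^{p+1}+C^N\rho_j^p\,\E\,\#\{\text{merges and junctions in grids } j,\ j+1\} \ .
\]
Also $b^p_j\lesssim\rho_j^{p-n}\Psi_0\to0$. By \eqref{geometric_eq} and \eqref{count_eq}, the sums $Y_p \mathrel{\mathop:}= \sum_j\rho_j^{n-p}b^p_j$ therefore satisfy
\[
Y_p\le\frac{4N}{n-p}\,Y_{p+1}+C^N\M(S) \ ,\qquad Y_{n-2}=0 \ .
\]
Since $\prod_{q=1}^N(4N/q)\le e^{4N}$, we obtain $Y_0\lesssim\M(S)$. For $n\le2$ this is trivial. The vertices that are not clean are counted by \eqref{count_eq}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{two_prop}]
By downward induction on $j$ we assign to each vertex $v$ of grid $j$ an orientation $o(v)$ of the cells of $A_j$ that contain $v$. It will be coherent whenever $v$ is regular and $b(v)=0$.

Let $v',v''$ be a pair whose image $\bar v$ is good. The cells at $v'$ and $v''$ that are not connectors inherit their orientation from $o(\bar v)$. Each connector subdivides an edge of $K(\bar v)$, so it has an orientation that is coherent with both of its neighbors along this edge. An edge between two connectors closes a circle whose other edges are coherent, so it is coherent too. This defines $o(v')$ and $o(v'')$, and they agree on common cells. If $\bar v$ is bad, we choose $o(v')$ and $o(v'')$ coherent if possible, and arbitrarily otherwise.

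\medskip

\noindent Let $u_j$ be $\frac12$ times the sum of the cells of $A_j$, each oriented according to its lowest vertex. Then Lemma~\ref{telescope_lem} applies with the subgroup $\Z$. Call a cell of $A_j$ \textbf{ambiguous} if two of its vertices orient it differently.

The chain $y_j$ vanishes on every cell whose lowest vertex is good. The chain $\partial u_j$ vanishes on $\sigma$ if a vertex of $\sigma$ has a good image and no cell containing $\sigma$ is ambiguous. In view of Lemma~\ref{bad_lem}, the estimate $\E\,\M(Z)\lesssim\M(S)$ follows from the claim below. Then $S'=S-u_0+Z$ is as required for a suitable outcome.

\medskip

\noindent \textbf{Claim.} $\sum_j\rho_j^n\,\E\,\#\{\textit{ambiguous cells of } A_j\}\lesssim\M(S)$.

\medskip

\noindent Call an edge of the grid \emph{conflicting} if its endpoints orient some cell differently. Every ambiguous cell has such an edge. If both endpoints of a conflicting edge have good images, then these images are distinct and span a conflicting edge. Indeed, if the cell in question is a connector, then by coherence the conflict also occurs on its neighbor across the lower or upper facet that contains the edge, and this neighbor is not a connector.

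Since $A_l=0$ for large $l$, each ambiguous $\tau\in A_j$ thus has a direction $i$ and an index $l>j$ such that:
\begin{enumerate}
\item[(a)] the side of $\tau$ in direction $i$ survives up to grid $l-1$;
\item[(b)] some vertex of $\tau$ is mapped to a bad vertex of grid $l$.
\end{enumerate}
Fix $j$, $l$, $i$ and the set $I\ni i$ of directions of $\tau$. We divide the cells of $A_j$ with directions $I$ into groups. Two cells belong to the same group if their coordinates in $I$ agree and their remaining coordinates have the same image in grid $l$. Properties (a) and (b) depend only on the group.

We first count one cell in each group. For a given bad vertex there are at most $3$ positions in direction $i$ that satisfy (a) and (b), and at most $3\rho_l/\rho_j$ positions in each other direction of $I$. After multiplying by $\rho_j^n$ and summing over $j<l$, a bad vertex of grid $l$ contributes $\lesssim\rho_l^n$. By Lemma~\ref{bad_lem} these cells contribute $\lesssim\M(S)$ in total.

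It remains to count the other cells. A group produces a cell of $A_l$ exactly if its size is odd and all its sides survive. Given $A_j$, the sides survive independently of the grouping, with probability equal to the ratio of the weights in grids $j$ and $l$. Hence, summing over all $I$,
\[
\E\sum_{\text{groups}}w_j\cdot(\text{size}-1)\le\Psi_j-\Psi_l \ .
\]
Given $A_j$, property (a) is also independent of the grouping, and it has probability at most $4\rho_j/\rho_l$. By \eqref{geometric_eq} and one more geometric series, the remaining cells contribute
\[
\lesssim\sum_{j<l}\frac{\rho_j}{\rho_l}\sum_{j\le p<l}\Delta_p\le4N^2\sum_p\Delta_p\lesssim\M(S) \ .
\]
This proves the claim.
\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem~\ref{upper_thm}]
By the deformation theorem \cite[4.2.9]{fed69}, $T$ differs from an integral polyhedral cycle by the boundary of an integral current of arbitrarily small mass. So we may assume that $T$ is polyhedral. Then $\Fill_\R(T)$ is the infimum of $\M(S)$ over real polyhedral chains $S$ with $\partial S=T$, see \cite[4.2.23, 4.2.24]{fed69}.

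Fix such an $S$, of dimension $n$, and deform it onto a uniformly translated grid of side $\varepsilon$ as in \cite{white99}. The coefficient of an $n$-cell in the resulting cellular chain $P$ is the intersection number of $S$ with the dual cell. The boundary $\partial P$ is integral, and $T-\partial P$ bounds an integral current of expected mass $O(\varepsilon)$.

By Fubini's theorem $\E\,\M(P)$ is at most the integral, with respect to $\|S\|$, of the $\ell_1$-norm of the unit tangent $n$-vector of $S$. Hence
\[
\E\,\M(P)\le\binom Nn^{1/2}\M(S)\le2^{N/2}\M(S) \ .
\]
We apply Propositions~\ref{half_prop} and~\ref{two_prop} to $P$, after rescaling, and let $\varepsilon\to0$. This gives $\Fill_\Z(T)\le C^N\M(S)$. Together with Theorem~\ref{lower_thm} we obtain $e^{N/1000}\le\Gamma_N\le C^N$ for all large $N$.
\end{proof}

\end{document}
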